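\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\M}{\mathcal{M}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\I}{\mathcal{I}}

\begin{document}

\title{Massless electron limit of the Vlasov--Poisson--Boltzmann system with large data}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Models of ion dynamics in a plasma usually replace the electrons by the Boltzmann relation, which makes their density an exponential of the electric potential. We derive this relation from a two-species Vlasov--Poisson--Boltzmann system as the mass ratio $\eps^2$ tends to zero. The result holds for renormalized solutions with data of arbitrary size and for every electron collision frequency between $\eps$ and $1/\eps$ in order. No regularity or compactness is assumed. If the wall thermalizes the electrons, the solutions converge globally in time to weak solutions of the Vlasov--Poisson system for ions. If the plasma is insulated and the electrons start at equilibrium, they converge to the variable-temperature model of Bardos, Golse, Nguyen and Sentis for as long as that model has a regular solution.
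\end{abstract}

\section{Introduction}

An electron is thousands of times lighter than an ion. On the time scale of the ions, the electrons cross the plasma and collide many times, and one expects them to stay in thermal equilibrium with the electric field. This assumption underlies the theory of ion acoustic waves and plasma expansion. It leads to the Vlasov--Poisson system for ions, or with massless electrons:
\begin{equation}\label{ion}
\begin{cases}
\partial_t f+v\cdot\nabla_x f-\nabla_x\phi\cdot\nabla_v f=0,\\[1mm]
-\Delta\phi=\rho-\dfrac{e^{\beta\phi}}{\int_\Omega e^{\beta\phi}dx},\qquad \rho=\displaystyle\int_{\R^3}f\,dv .
\end{cases}
\end{equation}
Here $f(t,x,v)$ is the ion distribution, $\phi$ is the potential and $1/\beta$ is the electron temperature. The formula for the electron density is the \emph{Boltzmann relation}. For the Cauchy problem with constant $\beta$ we refer to \cite{B91,GPI}.

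Our goal is to derive \eqref{ion} from a model in which both species are kinetic. Let $\eps^2$ be the ratio of the electron mass to the ion mass. Measure time by the transit time of the ions, and the velocity of each species by its thermal speed. With collisions retained for the electrons only, one obtains the system proposed by Bardos, Golse, Nguyen and Sentis \cite{BGNS}:
\begin{align}
&\partial_t f^\eps+v\cdot\nabla_x f^\eps-\nabla_x\phi^\eps\cdot\nabla_v f^\eps=0,\label{f}\\
&\eps\partial_t F^\eps+v\cdot\nabla_x F^\eps+\nabla_x\phi^\eps\cdot\nabla_v F^\eps=\eta\,Q(F^\eps,F^\eps),\label{F}\\
&-\Delta\phi^\eps=\rho^\eps-n^\eps,\qquad \rho^\eps=\int_{\R^3}f^\eps dv,\quad n^\eps=\int_{\R^3}F^\eps dv.\label{P}
\end{align}
The Debye length is fixed, and we set it equal to one. The Boltzmann operator is
\[
Q(F,F)=\int_{\R^3}\int_{S^2}B\,(F'F'_*-FF_*)\,d\sigma dv_*,
\]
where $F_*,F',F'_*$ are the values of $F$ at $v_*$ and at $v',v'_*=\frac12(v+v_*)\pm\frac12|v-v_*|\sigma$. The kernel $B$ depends on $|v-v_*|$ and on the deflection angle. We assume that
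\begin{equation}\label{B}
B>0\ \text{a.e.},\qquad \int_{|v|\le R}\int_{S^2}B\,d\sigma dv\le C_R(1+|v_*|)\quad\text{for all }R>0.
\end{equation}
This includes hard spheres, and hard and soft potentials with a positive integrable angular part. The collision frequency $\eta=\eta_\eps$ is only required to satisfy
\begin{equation}\label{eta}
\eps/\eta\to0\quad\text{and}\quad \eps\eta\to0\qquad\text{as }\eps\to0.
\end{equation}

We recall what is known about this limit. For bounded $\eta$ and an insulated plasma, \cite{BGNS} identifies the limit as \eqref{ion}, with $\beta(t)$ fixed by conservation of energy, and studies the Cauchy problem for that model. The derivation there is conditional: uniform regularity and convergence of the solutions are assumed. Flynn and Guo \cite{FG} proved a massless electron limit for the Vlasov--Poisson--Landau system. Their result concerns smooth solutions with electrons close to equilibrium, on a finite time interval. A fluid version of the limit is proved in \cite{GGPS}. Other results use a linear Fokker--Planck operator, which imposes the temperature at every point. With this operator, Herda \cite{H} obtained a drift--diffusion equation for the electrons from renormalized solutions, and Herda and Rodrigues \cite{HR} treated a range of scalings with a fixed ion background. To our knowledge, no unconditional large-data derivation of \eqref{ion} from nonlinear electron collisions is known.

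In this paper we give such a derivation. We start from the method used by Wu, Lin and Liu \cite{WLL}, following \cite{EM,MT}, for the diffusion limit of several charged species. In that method one free energy inequality, containing the Darroz\`es--Guiraud information \cite{DG} at the wall, supplies all the uniform bounds. Renormalization and velocity averaging then make it possible to pass to the limit in the force term. Three further difficulties arise here.

First, the electrons can oscillate at frequency $1/\eps$, so averaging gives no compactness on the ion time scale. We work instead on time windows of length $\eps$, as in the study of large-time behavior \cite{D,DD,L}.

Second, the limit on a window is a local Maxwellian whose coefficients are merely measurable, and it solves a Vlasov equation with an $L^2$ force. The classical classification of Maxwellian solutions (see \cite{D,DD,BGNS}) differentiates these coefficients. We replace it by a rescaling of the renormalized equation at large velocities. This rescaling needs no integrability of the coefficients, and it also carries the wall temperature into the domain.

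Third, renormalized solutions are not known to conserve energy, so the equation for $\beta(t)$ in \cite{BGNS} cannot be obtained by passing to the limit. We show that the energy and entropy inequalities bound $\beta$ from opposite sides. The gap between the two bounds is linear in the error made on the ions, and this closes a Gronwall argument.

Section 2 contains the definitions and the main results, Theorems \ref{T1} and \ref{T2}. In Section 3 we collect the uniform estimates and then prove both theorems.

\section{Preliminaries and main results}

\subsection{Boundary and initial conditions}

Let $\Omega$ be either a smooth bounded connected open subset of $\R^3$, with outer normal $\nu$, or the torus $\mathbb T^3$. On the torus all boundary terms are omitted. We write $\iint$ for integration over $\Omega\times\R^3$, $\gamma$ for the trace, and $R_xv=v-2(v\cdot\nu)\nu$. The potential has zero mean and satisfies $\partial_\nu\phi^\eps=0$. The ions are reflected specularly. The electrons obey the Maxwell condition with accommodation coefficient $\alpha=\alpha_\eps\in[0,1]$:
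\begin{equation}\label{bc}
\gamma F(t,x,v)=(1-\alpha)\,\gamma F(t,x,R_xv)+\alpha\,\lambda(t,x)M(v)\qquad\text{for }v\cdot\nu<0,
\end{equation}
where
\[
M(v)=\frac1{2\pi}e^{-|v|^2/2},\qquad \lambda=\int_{v\cdot\nu>0}\gamma F\;v\cdot\nu\,dv .
\]
We consider two cases.
\begin{itemize}
\item[(T)] \emph{Thermal wall.} $\Omega$ is a bounded domain, $\alpha>0$ and $\eps/\alpha\to0$.
\item[(I)] \emph{Insulated plasma.} Either $\Omega=\mathbb T^3$, or $\alpha=0$ and $\Omega$ is a bounded domain such that no nonzero field $b_0+\omega\times x$ is tangent to $\partial\Omega$.
\end{itemize}
The geometric condition in (I), which also appears in \cite{BGNS}, rules out rotating equilibria.

The initial data $f_0$ and $F_0^\eps$ are nonnegative and have mass one. With $\phi_0^\eps$ the corresponding potential, we assume that
\begin{equation}\label{data}
\|f_0\|_{L^\infty}+\iint|v|^2f_0+\iint F_0^\eps\big(|v|^2+|\log F_0^\eps|\big)+\|\nabla\phi_0^\eps\|_{L^2}^2\le C_0,
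\end{equation}
where $C_0$ is arbitrary but independent of $\eps$. The energy, the electron entropy and the entropy production are
\begin{gather*}
\E^\eps(t)=\frac12\iint|v|^2(f^\eps+F^\eps)+\frac12\int_\Omega|\nabla\phi^\eps|^2,\qquad H(F)=\iint F\log F,\\
D(F)=\frac14\iint\int_{\R^3}\int_{S^2}B\,(F'F'_*-FF_*)\log\frac{F'F'_*}{FF_*}.
\end{gather*}
In case (T) the Darroz\`es--Guiraud information is
\[
\I(F)=\int_{\partial\Omega}\int_{v\cdot\nu>0}\gamma F\log\frac{\gamma F}{\lambda M}\;v\cdot\nu\,dvdS\ \ge0 .
\]
In case (I) we put $\I=0$.

\subsection{Main results}

We call $g$ a \emph{weak solution} of $\partial_tg+v\cdot\nabla_xg+E\cdot\nabla_vg=S$ with specular reflection and datum $g_0$ if
\[
\int_0^\infty\!\!\iint\big\{g\,(\partial_t\xi+v\cdot\nabla_x\xi+E\cdot\nabla_v\xi)+S\xi\big\}+\iint g_0\,\xi(0)=0
\]
for every $\xi\in C^1_c([0,\infty)\times\overline\Omega\times\R^3)$ such that $\xi(t,x,v)=\xi(t,x,R_xv)$ on $\partial\Omega$. For $\Theta=\Theta(p,v)\in C_c(\R\times\R^3)$ we write
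\[
\Theta[F]=\Theta(\log F,v),\qquad\text{with }\Theta[F]=0\text{ where }F=0.
\]

\begin{definition}\label{def}
A renormalized solution of \eqref{f}--\eqref{P} is a triple $(f^\eps,F^\eps,\phi^\eps)$ with the following properties.

(1) The functions $f^\eps(t)$ and $F^\eps(t)$ are nonnegative with mass one, and $\phi^\eps(t)\in H^1(\Omega)$ has zero mean and solves the Neumann problem \eqref{P}.

(2) $f^\eps$ is a weak solution of \eqref{f} with specular reflection and datum $f_0$. It is weakly continuous in time with values in $L^2$, and $\|f^\eps(t)\|_{L^p}\le\|f_0\|_{L^p}$ for $p=2,\infty$.

(3) $F^\eps\in C([0,\infty);L^1)$ and $F^\eps(0)=F^\eps_0$. There is a measurable trace $\gamma F^\eps\ge0$ satisfying \eqref{bc} a.e., with $\lambda<\infty$ a.e.\ in case (T). For all $\Theta\in C^1_c(\R\times\R^3)$, $\xi\in C^1([0,\infty)\times\overline\Omega)$ and $t_1<t_2$,
\begin{multline}\label{green}
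\eps\Big[\iint\Theta[F^\eps]\xi\Big]_{t_1}^{t_2}+\int_{t_1}^{t_2}\!\!\int_{\partial\Omega}\int_{\R^3}\Theta[\gamma F^\eps]\,\xi\,v\cdot\nu
=\int_{t_1}^{t_2}\!\!\iint\Big\{\Theta[F^\eps](\eps\partial_t\xi+v\cdot\nabla_x\xi)\\
+\xi\,\nabla\phi^\eps\cdot(\nabla_v\Theta)[F^\eps]+\eta\,\xi\,(\partial_p\Theta)[F^\eps]\frac{Q(F^\eps,F^\eps)}{F^\eps}\Big\}.
\end{multline}

(4) For every $t\ge0$,
\begin{equation}\label{free}
\E^\eps(t)+H(F^\eps(t))+\frac\eta\eps\int_0^tD(F^\eps)\,ds+\frac\alpha\eps\int_0^t\I(F^\eps)\,ds\le\E^\eps(0)+H(F_0^\eps).
\end{equation}
In case (I) we also have $\E^\eps(t)\le\E^\eps(0)$ and $H(F^\eps(t))\le H(F^\eps_0)$.
\end{definition}

\begin{remark}
This is the DiPerna--Lions notion of solution \cite{DL}, in the form given by the constructions of Lions \cite{L} and Mischler \cite{Mi00,Mi10}. Formula \eqref{green} is usually stated for products $\Theta=\chi(p)\zeta(v)$, and it extends by density. Those constructions are written for one mobile species. The ions add a linear transport equation with bounded solution, which passes to the limit in the approximation scheme as in Step 1 below. We do not repeat the existence proof. Our theorems apply to every solution in the sense of Definition \ref{def}, however it is obtained.
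\end{remark}

Let $\rho\in L^{5/3}(\Omega)$ be a probability density and let $\beta>0$. By Lemma \ref{PB} below, the Poisson equation in \eqref{ion} with Neumann condition has a unique solution $\Phi[\rho,\beta]$ of zero mean. We set
\[
N[\rho,\beta]=\frac{e^{\beta\Phi[\rho,\beta]}}{\int_\Omega e^{\beta\Phi[\rho,\beta]}dx},\qquad
\M[\rho,\beta,u]=N[\rho,\beta](x)\Big(\frac\beta{2\pi}\Big)^{3/2}e^{-\beta|v-u|^2/2},
\]
and
\[
W[\rho,\beta]=\frac12\int_\Omega|\nabla\Phi[\rho,\beta]|^2,\qquad h[\rho,\beta]=\int_\Omega N[\rho,\beta]\log N[\rho,\beta].
\]
The total energy and the electron entropy of this state are
\begin{gather*}
\mathsf E(f,\beta,u)=\frac12\iint|v|^2f+\frac3{2\beta}+\frac{|u|^2}2+W[\rho,\beta],\\
\mathsf H(\rho,\beta)=h[\rho,\beta]+\frac32\log\frac\beta{2\pi e}.
\end{gather*}

\begin{definition}
A regular solution on $[0,T]$ consists of a compactly supported function $\bar f\in C^1([0,T]\times\overline\Omega\times\R^3)$ and a positive function $\bar\beta\in C^1([0,T])$ that solve \eqref{ion} with specular reflection and datum $f_0$. In case (T) we require $\bar\beta=1$. In case (I) we require that $\mathsf E(\bar f(t),\bar\beta(t),0)$ be constant, which is the model of \cite{BGNS}.
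\end{definition}

In both theorems we assume \eqref{B}, \eqref{eta} and \eqref{data}, and $(f^\eps,F^\eps,\phi^\eps)$ is any family of renormalized solutions.

\begin{theorem}[Thermal wall]\label{T1}
Assume (T). Every sequence $\eps\to0$ has a subsequence along which, for all $T>0$ and $1\le r<2$,
\begin{align}
f^\eps(t)&\to f(t)&&\text{in }L^1(\Omega\times\R^3)\text{ for every }t\in[0,T],\label{c1}\\
F^\eps&\to\M[\rho,\beta,0]&&\text{in }L^1((0,T)\times\Omega\times\R^3),\label{c2}\\
\phi^\eps&\to\Phi[\rho,\beta]&&\text{in }L^2(0,T;W^{1,r}(\Omega)),\label{c3}
\end{align}
with $\beta=1$ and $\rho=\int f\,dv$. The limit $f$ is a global weak solution of \eqref{ion} with specular reflection and datum $f_0$. If a regular solution exists on $[0,T]$, the whole family converges to it on $[0,T]$.
\end{theorem}

\begin{theorem}[Insulated plasma]\label{T2}
Assume (I). Put $\E_0=\limsup\E^\eps(0)$ and $H_0=\limsup H(F_0^\eps)$.

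(1) Every sequence $\eps\to0$ has a subsequence along which \eqref{c1} holds for all $T$, and
\begin{equation}\label{rel}
\inf_{(\beta,u)\in\A(t)}\big\|F^\eps(t)-\M[\rho(t),\beta,u]\big\|_{L^1(\Omega\times\R^3)}\to0\qquad\text{for a.e. }t>0.
\end{equation}
Here $\A(t)$ is the set of pairs $(\beta,u)\in(0,\infty)\times\R^3$, with $u=0$ unless $\Omega=\mathbb T^3$, such that
\begin{equation}\label{adm}
\mathsf E(f(t),\beta,u)\le\E_0,\qquad \mathsf H(\rho(t),\beta)\le H_0 .
\end{equation}

(2) Let $(\bar f,\bar\beta)$ be a regular solution on $[0,T]$, and suppose that
\begin{equation}\label{prep}
\E_0\le\mathsf E(f_0,\bar\beta(0),0),\qquad H_0\le\mathsf H(\rho_0,\bar\beta(0)),\qquad\text{where }\rho_0=\int f_0\,dv.
\end{equation}
This holds, for example, if $F_0^\eps=\M[\rho_0,\bar\beta(0),0]$. Then the whole family satisfies \eqref{c1}--\eqref{c3} with $f=\bar f$ and $\beta=\bar\beta(t)$.
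\end{theorem}

\begin{remark}
Theorem \ref{T1} and Theorem \ref{T2}(1) require no preparation of the electrons. For an insulated plasma with unprepared electrons, we obtain the Boltzmann relation but only the bounds \eqref{adm} on the temperature. We do not identify the temperature in that case, because Definition \ref{def} allows a loss of energy.
\end{remark}

\begin{remark}
Formally, the range of parameters cannot be enlarged. If $\eta\sim\eps$, collisions act only on the ion time scale. If $\eta\sim1/\eps$, the same is true of heat conduction. If $\alpha\sim\eps$, it is true of the heat exchange with the wall.
\end{remark}

\section{Proof of Theorems \ref{T1} and \ref{T2}}

\subsection{Uniform estimates and auxiliary results}

\begin{lemma}\label{unif}
There is a constant $C$, independent of $\eps$ and $t$, such that
\begin{equation}\label{bounds}
\iint|v|^2f^\eps+\iint F^\eps\big(|v|^2+|\log F^\eps|\big)+\|\phi^\eps\|_{H^1}+\|\rho^\eps\|_{L^{5/3}}\le C.
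\end{equation}
Moreover, $d^\eps=(1+\eta^2)D(F^\eps)+\I(F^\eps)$ tends to zero in $L^1(0,\infty)$. Finally, for $\chi\in C_c^1(\R)$ and $R>0$,
\begin{equation}\label{coll}
\eta\int_\Omega\int_{|v|\le R}\Big|\frac{\chi'(\log F^\eps)}{F^\eps}Q(F^\eps,F^\eps)\Big|\,dvdx\le C_{\chi,R}\big(d^\eps+\sqrt{d^\eps}\big),
\end{equation}
and the same bound holds for the collision term in \eqref{green}.
\end{lemma}

\begin{proof}
Distinguishing whether or not $s\ge e^{-|v|^2/8}$, we find
\[
s|\log s|\le s\log s+\tfrac14|v|^2s+Ce^{-|v|^2/16}.
\]
Together with \eqref{free} and \eqref{data}, this bounds the first three terms of \eqref{bounds}. The fourth follows from $\rho^\eps\le C\|f^\eps\|_\infty^{2/5}(\int|v|^2f^\eps dv)^{3/5}$. Inequality \eqref{free} also gives
\[
\int_0^\infty d^\eps dt\le C\big(\eps/\eta+\eps\eta+\eps/\alpha\big)\to0,
\]
where the last term is absent in case (I).

Put $G=\sqrt{F^\eps}$ and $q=G'G'_*-GG_*$. The inequality $(a-b)\log(a/b)\ge4(\sqrt a-\sqrt b)^2$ yields
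\begin{equation}\label{q}
\iint\int_{\R^3}\int_{S^2}Bq^2\le D(F^\eps).
\end{equation}
The integrand of $Q$ is $B(q^2+2GG_*q)$. In \eqref{coll} and in \eqref{green} it is multiplied by a bounded factor supported where $F^\eps$ and $|v|$ are bounded. The Cauchy--Schwarz inequality, \eqref{B} and \eqref{bounds} bound the result by $C\eta(D+\sqrt D)$, which proves \eqref{coll}.
\end{proof}

The next lemma concerns the Poisson--Boltzmann equation. Its $L^1$ estimate is the classical one of Brezis and Strauss \cite{BS}.

\begin{lemma}\label{PB}
Let $\rho\in L^{5/3}(\Omega)$ be a probability density and let $\beta>0$. There is a unique $\Phi\in H^1(\Omega)$ of zero mean, with $e^{\beta\Phi}\in L^1$, that solves $-\Delta\Phi=\rho-e^{\beta\Phi}/\int e^{\beta\Phi}$ with Neumann condition. It has the following properties.

(1) For any two pairs $(\rho_1,\beta_1)$ and $(\rho_2,\beta_2)$,
\begin{equation}\label{contr}
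\|N[\rho_1,\beta_1]-N[\rho_2,\beta_2]\|_{L^1}\le\|\rho_1-\rho_2\|_{L^1}+2|\beta_1-\beta_2|/\beta_2.
\end{equation}

(2) Suppose that $\|\rho\|_{L^{5/3}}$, $\beta$ and $1/\beta$ are at most $K$. Then $|\Phi|\le C_K$ and $1/C_K\le N\le C_K$. On this set, $W$ and $h$ are Lipschitz functions of $\rho$ for the $L^1$ norm, uniformly in $\beta$.

(3) For fixed $\rho$, $h$ is nondecreasing in $\beta$ and $W$ is nonincreasing in $\beta$.
\end{lemma}

\begin{proof}
In terms of $U=\log N$ the problem reads $-\Delta U+\beta e^U=\beta\rho$. A solution is obtained by minimizing over $H^1$ the convex functional $\int(\frac1{2\beta}|\nabla U|^2+e^U-\rho U)$, which is coercive because $\int\rho=1$. The equation can be tested against any function in $H^1\cap L^\infty$. Two solutions satisfy
\[
-\Delta(U_1-U_2)+\beta_2(N_1-N_2)=\beta_2(\rho_1-\rho_2)+(\beta_1-\beta_2)(\rho_1-N_1).
\]
Testing with Lipschitz approximations of $\operatorname{sign}(U_1-U_2)$ gives \eqref{contr}, and hence uniqueness.

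Testing with $\min(N,k)^{2/3}$ and letting $k\to\infty$ gives $\|N\|_{L^{5/3}}\le\|\rho\|_{L^{5/3}}$. Thus $\Phi$ is bounded in $W^{2,5/3}\subset L^\infty$, and the bounds on $N$ follow. The Lipschitz properties follow from these bounds, from \eqref{contr} and from
\[
W_1-W_2=\frac12\int(\Phi_1+\Phi_2)(\rho_1-N_1-\rho_2+N_2).
\]

For (3), take $\rho_1=\rho_2$. By convexity,
\[
W_2-W_1\ge\int\Phi_1(N_1-N_2),\qquad h_2-h_1\ge\beta_1\int\Phi_1(N_2-N_1).
\]
Hence $W_2-W_1+(h_2-h_1)/\beta_1\ge0$, and the same holds with the indices exchanged. Adding the two inequalities shows that $h_1\le h_2$ if $\beta_1<\beta_2$. The exchanged inequality then gives $W_2\le W_1$.
\end{proof}

We shall use the following known facts.
\begin{itemize}
\item[(F1)] \emph{Velocity averaging} \cite{DLM,PS}. Let $g_k$ be bounded in $L^\infty((0,T)\times\Omega\times\R^3)$. Suppose that $(\partial_t+v\cdot\nabla_x)g_k=\operatorname{div}_vA_k+r_k$, with $A_k$ and $r_k$ bounded in $L^1_{\rm loc}$. Then $\int g_k\zeta\,dv$ is relatively compact in $L^2((0,T)\times\Omega)$ for every $\zeta\in C_c^\infty(\R^3)$.
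\item[(F2)] \emph{Regularity of the gain term} \cite{L,BD}. Let $\theta\in C_c^\infty(0,\infty)$ and put $P(G)=\int_{\R^3}\int_{S^2}\theta(|v-v_*|)G'G'_*\,d\sigma dv_*$. Then $\|\nabla_vP(G)\|_{L^2(\R^3)}\le C\|(1+|v|)G\|^2_{L^2(\R^3)}$.
\item[(F3)] If $F\ge0$, $(1+|v|^2)F\in L^1(\R^3)$ and $F'F'_*=FF_*$ a.e., then either $F=0$ or $F=\exp(a+b\cdot v-c|v|^2)$ with $c>0$; see \cite{G}.
\item[(F4)] \emph{Traces} \cite{Mi00a,Mi10}. Let $E\in L^1(0,T;W^{1,1}(\Omega))$ and $S\in L^1$. A bounded distributional solution of $\partial_tg+v\cdot\nabla_xg+E\cdot\nabla_vg=S$ is continuous in time with values in $L^1_{\rm loc}$, and it has a bounded trace $\gamma g$ for which Green's formula holds. For smooth $\Gamma$, the function $\Gamma(g)$ solves the same equation with source $\Gamma'(g)S$ and has trace $\Gamma(\gamma g)$.
\item[(F5)] Solutions of the Neumann problem satisfy $\|\nabla\psi\|_{L^1}\le C\|\Delta\psi\|_{L^1}$.
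\end{itemize}

\begin{lemma}\label{kato}
Let $E\in L^\infty(0,T;W^{1,5/3}(\Omega))$ and $S\in L^1$. Let $g$ be a bounded weak solution of $\partial_tg+v\cdot\nabla_xg+E\cdot\nabla_vg=S$ with specular reflection, such that $\int|g|\,dv\in L^\infty(0,T;L^{5/3})$. Then
\[
\|g(t)\|_{L^1}\le\|g_0\|_{L^1}+\int_0^t\|S\|_{L^1}ds,
\]
and $\|g(t)\|_{L^2}=\|g_0\|_{L^2}$ if $S=0$.
\end{lemma}

\begin{proof}
Extend $\nu$ to a smooth unit field near $\partial\Omega$. Compare Green's formula with the weak formulation for the test functions $\xi(t,x,v)+\xi(t,x,R_xv)$, with $\xi$ supported near the boundary. This shows that $\gamma g$ is invariant under $v\mapsto R_xv$.

Now test the equation for $\Gamma(g)$ against a radial cutoff $\zeta(v/R)$, where $\Gamma(s)=s^2$ or $\Gamma(s)=\sqrt{s^2+\kappa^2}-\kappa$. The boundary term vanishes by symmetry. The force term is $O(1/R)$ because $W^{1,5/3}\subset L^{5/2}$. Let $R\to\infty$ and then $\kappa\to0$.
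\end{proof}

\subsection{Massless limit as $\eps\to0$}

We treat both cases together. In case (T) we define $\A(t)=\{(1,0)\}$. Steps 1--5 prove \eqref{rel} and its consequences, and Step 6 deals with regular solutions.

\medskip
\textit{Step 1. Weak limit of the ions and choice of times.}

For $\xi\in C_c^1(\Omega\times\R^3)$, the functions $t\mapsto\iint f^\eps\xi$ are uniformly Lipschitz, by \eqref{f} and \eqref{bounds}. After extracting a subsequence, $f^\eps$ therefore converges to some $f$ weakly in $L^2$, locally uniformly in time. By the energy bound, $\rho(t)=\int f(t)\,dv$ is a probability density, and
\begin{equation}\label{rho}
\rho^\eps(t_\eps)\rightharpoonup\rho(t)\quad\text{in }L^{5/3}(\Omega)\qquad\text{whenever }t_\eps\to t.
\end{equation}
By \eqref{bounds} and the Dunford--Pettis theorem, we may also assume that, for all $T$, $n^\eps\rightharpoonup n$ in $L^1((0,T)\times\Omega)$ and $\phi^\eps\rightharpoonup\phi$ in $L^2(0,T;H^1)$. Then $-\Delta\phi=\rho-n$.

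By (F1) and the density of tensor products, the averages $\int f^\eps\nabla_v\xi\,dv$ converge strongly in $L^2_{t,x}$ for every test function $\xi$. Hence $f$ is a weak solution of the Vlasov equation with force $-\nabla\phi$, specular reflection and datum $f_0$.

The function $t\mapsto\int_0^1d^\eps(t+\eps\tau)\,d\tau$ tends to zero in $L^1(0,\infty)$. After a last extraction,
\begin{equation}\label{good}
\int_0^1d^\eps(t+\eps\tau)\,d\tau\to0\qquad\text{for a.e. }t>0.
\end{equation}
Fix such a time $t$ and an arbitrary further subsequence $\eps_k$. For $\tau\in[0,1]$ put
\[
F_k(\tau)=F^{\eps_k}(t+\eps_k\tau),\qquad \phi_k(\tau)=\phi^{\eps_k}(t+\eps_k\tau).
\]
These functions satisfy \eqref{bounds}, and they satisfy \eqref{green} with $\eps$ replaced by $1$. By \eqref{coll} and \eqref{good}, their collision terms tend to zero in $L^1$. In Steps 2--5 we extract subsequences of $k$ freely.

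\medskip
\textit{Step 2. Strong convergence of the electrons on the fast time scale.}

The argument of this step is in the spirit of \cite{L}. Write $\mathcal O=(0,1)\times\Omega$, and let $G\ge0$ be the weak $L^2$ limit of $G_k=\sqrt{F_k}$. Choose $\chi_K\in C^1_c(\R)$ such that $0\le\chi_K(p)\le e^{p/2}$, with equality for $|p|\le K$. By \eqref{bounds},
\begin{equation}\label{trunc}
\int_\Omega\int_{|v|\le R}|G_k-\chi_K(\log F_k)|^2\le C_Re^{-K}+C/K\qquad\text{for all }\tau .
\end{equation}
Fact (F1) applies to $\chi_K(\log F_k)$. Letting $K\to\infty$, we get $\int G_k\zeta\,dv\to\int G\zeta\,dv$ in $L^2(\mathcal O)$ for every $\zeta\in L^2(\R^3)$. Since tensor products span a dense subspace of $L^2(\R^6)$,
\begin{equation}\label{prod}
\int_{\R^6}G_kG_{k*}\Psi\,dvdv_*\to\int_{\R^6}GG_*\Psi\,dvdv_*\quad\text{in }L^1(\mathcal O),\qquad\Psi\in L^2(\R^6).
\end{equation}

Let $q_k=G_k'G'_{k*}-G_kG_{k*}$, and let $Z$ be a bounded set of triples $(v,v_*,\sigma)$. For fixed $(\tau,x)$, the $L^2$ norm of $q_k$ is at most $C\int F_k\,dv$. Using \eqref{q} on the set $\{B\ge\kappa\}$, we obtain
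\[
\|q_k\|_{L^1(\mathcal O\times Z)}\le C_Z\Big(\frac1\kappa\int_0^1D(F_k)\,d\tau\Big)^{1/2}+C\,|Z\cap\{B<\kappa\}|^{1/2}.
\]
Since $B>0$ a.e., $q_k\to0$ in $L^1(\mathcal O\times Z)$. By \eqref{prod} and the pre-postcollisional change of variables, it follows that $G'G'_*=GG_*$ a.e. By (F3), for a.e.\ $(\tau,x)$ the function $F_\infty=G^2$ either vanishes for a.e.\ $v$ or has the form
\begin{equation}\label{max}
F_\infty=\exp\big(a(\tau,x)+b(\tau,x)\cdot v-c(\tau,x)|v|^2\big),\qquad c>0.
\end{equation}
The coefficients are measurable. We set $c=\infty$ at vacuum points.

To prove strong convergence, fix $\theta\ge0$, $\theta\not\equiv0$, in (F2), and put $L(G)=4\pi\int\theta(|v-v_*|)G_*dv_*$. Let $\omega_s$ be a mollifier in $v$ at scale $s$. By (F2) and \eqref{bounds},
\[
\|P(G_k)-P(G_k)*\omega_s\|_{L^1(\mathcal O;L^2_v)}\le Cs,
\]
and the same holds for $G$. For each $v$, the value $P(G_k)*\omega_s(v)$ has the form \eqref{prod} with a bounded, compactly supported $\Psi$. Therefore $P(G_k)\to P(G)=GL(G)$ in $L^1_{\rm loc}$. We also have $L(G_k)\to L(G)$ in $L^2_{\rm loc}$. Since $q_k\to0$, we have $G_kL(G_k)-P(G_k)\to0$ in $L^1_{\rm loc}$.

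Where \eqref{max} holds we have $L(G)>0$, so $G_k\to G$ locally in measure there. On the vacuum set the same is true, because the nonnegative functions $G_k$ tend weakly to zero. Vitali's theorem and \eqref{bounds} now give
\begin{equation}\label{strong}
F_k\to F_\infty\quad\text{in }L^1(\mathcal O\times\R^3).
\end{equation}
In particular, $F_\infty(\tau)$ has mass one for a.e.\ $\tau$.

\medskip
\textit{Step 3. Passage to the limit in the renormalized equation.}

Let $\phi_\infty$ be the weak limit of $\phi_k$ in $L^2(0,1;H^1)$. By \eqref{rho} and \eqref{strong},
\begin{equation}\label{poisson}
-\Delta\phi_\infty=\rho(t)-\int F_\infty\,dv,\qquad\partial_\nu\phi_\infty=0.
\end{equation}
By \eqref{strong}, $\Theta[F_k]$ and $(\nabla_v\Theta)[F_k]$ converge strongly in $L^2$. Thus, for $\xi\in C^1_c((0,1)\times\overline\Omega)$,
\begin{equation}\label{lim}
\int_0^1\!\!\iint\Big\{\Theta[F_\infty](\partial_\tau\xi+v\cdot\nabla_x\xi)+\xi\,\nabla\phi_\infty\cdot(\nabla_v\Theta)[F_\infty]\Big\}=\Lambda(\Theta,\xi),
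\end{equation}
where $\Lambda$ is the limit of the boundary term in \eqref{green}. We claim that
\begin{equation}\label{zero}
\Lambda(\Theta,\xi)=0\quad\text{if $\xi$ vanishes on $\partial\Omega$, or if $\Theta$ is radial in $v$.}
\end{equation}
The first alternative is clear. In case (I) the second follows from specular reflection.

In case (T) we compute $\Lambda$. For a.e.\ $(\tau,x)$, the functions $\gamma F_k$ and $\lambda_kM$ have the same outgoing flux. Since $s\log s-s+1\ge(\sqrt s-1)^2$,
\[
\int_{\partial\Omega}\int_{v\cdot\nu>0}\big(\sqrt{\gamma F_k}-\sqrt{\lambda_kM}\big)^2\,|v\cdot\nu|\,dvdS\le\I(F_k).
\]
For incoming $v$, condition \eqref{bc} places $\gamma F_k(v)$ between $\gamma F_k(R_xv)$ and $\lambda_kM(v)$. Hence the same bound holds on $\{v\cdot\nu<0\}$. The function $\Theta(\log s,v)$ is Lipschitz in $\sqrt s$. By \eqref{good}, we may therefore replace $\gamma F_k$ by $\lambda_kM$ in the boundary term, with an error that tends to zero.

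Let $\pi_{\tau,x}$ be the Young measure generated by $\log(\lambda_k/2\pi)$ when tested against $C_c(\R)$. It is a nonnegative measure on $\R$ of mass at most one. We obtain
\begin{equation}\label{wall}
\Lambda(\Theta,\xi)=\int_0^1\!\!\int_{\partial\Omega}\xi\int_\R\int_{\R^3}\Theta\big(\ell-\tfrac12|v|^2,v\big)\,v\cdot\nu\,dv\,d\pi_{\tau,x}(\ell)\,dSd\tau .
\end{equation}
If $\Theta$ is radial, the integrand is odd in $v$. This completes the proof of \eqref{zero}.

\medskip
\textit{Step 4. Identification of the Maxwellian.}

\begin{lemma}\label{rigid}
There are constants $\beta>0$ and $u\in\R^3$ such that $F_\infty=\M[\rho(t),\beta,u]$. If $\Omega$ is a bounded domain then $u=0$, and in case (T) we have $\beta=1$.
\end{lemma}

\begin{proof}
Throughout the proof $\chi\in C^1_c(\R)$, $\chi(-\infty)=0$ and $\zeta\in C^1_c(\R^3)$. All limits $R\to\infty$ are taken by dominated convergence. We determine $c$, $b$ and $a$ in turn.

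\emph{(a) The temperature.} In \eqref{lim} take $\Theta=\chi(p/R^2)\zeta(v/R)$ and set $v=Rw$. With $p_R=R^{-2}\log F_\infty(\tau,x,Rw)$, this gives
\begin{equation}\label{blow1}
\int_0^1\!\!\iint\chi(p_R)\Big\{\zeta\,(\partial_\tau\xi+Rw\cdot\nabla_x\xi)+\frac\xi R\nabla\phi_\infty\cdot\nabla\zeta\Big\}\,dwdxd\tau=R^{-3}\Lambda(\Theta,\xi).
\end{equation}
By \eqref{max}, $p_R\to-c|w|^2$ a.e., including at vacuum points.

First let $\xi$ have compact support in $\mathcal O$. Divide \eqref{blow1} by $R$ and let $R\to\infty$. Then let $\zeta$ concentrate at a coordinate vector $e_l$. We find $\partial_{x_l}\chi(-c)=0$ for $l=1,2,3$, so $\chi(-c)$ does not depend on $x$.

Next let $\xi=\xi(\tau)$ and let $\zeta$ be radial. The right-hand side of \eqref{blow1} vanishes by \eqref{zero}, and the term of order $R$ is absent. Let $R\to\infty$ and then let $\zeta$ concentrate on the unit sphere. We find that $\int_\Omega\chi(-c)\,dx$ does not depend on $\tau$.

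Since $\chi$ is arbitrary, $c$ is a constant in $(0,\infty]$. It is finite because $F_\infty$ has mass one. Thus there is no vacuum, and we set $\beta=2c$.

In case (T), divide \eqref{blow1} by $R$ for general $\xi$, use \eqref{wall}, and let $R\to\infty$. Letting $\zeta$ concentrate at $e_1$, we get
\[
\chi(-c)\int_{\mathcal O}\partial_{x_1}\xi\,dxd\tau=\chi(-\tfrac12)\int_0^1\!\!\int_{\partial\Omega}\xi\,\nu_1\,\pi_{\tau,x}(\R)\,dSd\tau.
\]
If $c\ne\frac12$, choose $\chi(-c)=1$, $\chi(-\frac12)=0$ and $\xi=x_1\xi_0(\tau)$ with $\int\xi_0\ne0$. This is a contradiction, so $\beta=1$.

\emph{(b) The velocity.} Now take $\Theta=\chi\big((p+c|v|^2)/R\big)\zeta(v/R)$ with $\chi(0)=0$. With $z_R=a/R+b\cdot w$, identity \eqref{lim} becomes
\begin{multline}\label{blow2}
\int_0^1\!\!\iint\Big\{\chi(z_R)\,\zeta\,(\partial_\tau\xi+Rw\cdot\nabla_x\xi)\\
+\xi\,\nabla\phi_\infty\cdot\Big(\beta\chi'(z_R)\zeta\,w+\frac{\chi(z_R)}R\nabla\zeta\Big)\Big\}\,dwdxd\tau=R^{-3}\Lambda(\Theta,\xi).
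\end{multline}
In case (T) we have $c=\frac12$. The integrand in \eqref{wall} then contains the factor $\chi(\ell/R)$, which tends to $\chi(0)=0$, so $R^{-4}\Lambda\to0$.

Divide \eqref{blow2} by $R$ and let $R\to\infty$. Using countable dense families of test functions, we see that for a.e.\ $\tau$
\begin{equation}\label{b}
\iint\chi(b\cdot w)\,\zeta(w)\,w\cdot\nabla\psi(x)\,dwdx=0.
\end{equation}
This holds for all $\psi\in C^1_c(\Omega)$. It holds for all $\psi\in C^1(\overline\Omega)$ if $\zeta$ is radial or if we are in case (T).

Fix such a $\tau$ and a ball $U\subset\Omega$. By \eqref{b}, $w\cdot\nabla_x\chi(b\cdot w)=0$ in $\mathcal D'(U)$ for every $w$ and $\chi$. Hence $b(x+w)\cdot w=b(x)\cdot w$ for a.e.\ $x\in U\cap(U-w)$. By Fubini's theorem,
\begin{equation}\label{korn}
(b(x)-b(y))\cdot(x-y)=0\qquad\text{for a.e. }(x,y)\in U\times U.
\end{equation}
Choose affinely independent points $y_0,\dots,y_3$ for which \eqref{korn} holds for a.e.\ $x$. Subtracting the identities for $y_l$ and $y_0$ shows that $b(x)\cdot(y_l-y_0)$ is an affine function of $x$. So $b$ is affine on $U$, and its gradient is skew-symmetric by \eqref{korn}. Since $\Omega$ is connected, $b=b_0(\tau)+\omega(\tau)\times x$.

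Suppose that $\Omega$ is a bounded domain. Integrating by parts in \eqref{b} gives
\[
\int_{\R^3}\chi(b\cdot w)\,\zeta(w)\,w\cdot\nu\,dw=0\qquad\text{on }\partial\Omega .
\]
In case (T), $\zeta$ and $\chi$ are arbitrary apart from $\chi(0)=0$. Hence $b=0$ on $\partial\Omega$, and so $b\equiv0$. In case (I), take $\zeta\ge0$ radial and $\chi(s)=s$ on a large interval. This gives $b\cdot\nu=0$ on $\partial\Omega$, and $b\equiv0$ by the assumption on $\Omega$.

Suppose that $\Omega=\mathbb T^3$. Periodicity gives $b=b(\tau)$. Take $\xi=\xi(\tau)$ in \eqref{blow2} and let $R\to\infty$ without dividing by $R$. The force term vanishes in the limit, because $b$ does not depend on $x$ and $\int_\Omega\nabla\phi_\infty dx=0$. Thus $\int\chi(b(\tau)\cdot w)\zeta(w)\,dw$ is constant in $\tau$ for all $\chi$ and $\zeta$, and so $b$ is constant.

In every case $b$ is a constant vector, and we set $u=b/\beta$.

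\emph{(c) The density.} Take $\Theta=\chi(p-b\cdot v+c|v|^2)\zeta(v)$ in \eqref{lim}, with $\int\zeta\,dv=0$ and $\int v\zeta\,dv=e_l$. Let $\xi$ have compact support in $\mathcal O$. We obtain
\[
\nabla_x\chi(a)=\beta\chi'(a)\nabla_x\phi_\infty .
\]
Apply this to $\tilde\chi_K(s)=K\tilde\chi(s/K)$, where $\tilde\chi\in C_c^1(\R)$ and $\tilde\chi(s)=s$ for $|s|\le1$. For a.e.\ $\tau$, $\nabla\tilde\chi_K(a)\to\beta\nabla\phi_\infty$ in $L^2(\Omega)$ as $K\to\infty$. By Poincar\'e's inequality, $\tilde\chi_K(a)$ minus its mean tends to $\beta\phi_\infty$ in $L^2(\Omega)$. Since $\tilde\chi_K(a)\to a$ pointwise, $a-\beta\phi_\infty$ does not depend on $x$.

The mass is one, so $\int F_\infty dv=e^{\beta\phi_\infty}/\int_\Omega e^{\beta\phi_\infty}dx$. By \eqref{poisson} and the uniqueness in Lemma \ref{PB}, this density equals $N[\rho(t),\beta]$ for a.e.\ $\tau$.
\end{proof}

\textit{Step 5. Return to the time scale of the ions.}

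Write $\M=\M[\rho(t),\beta,u]$ for the limit found in Lemma \ref{rigid}. Let $\xi\in C^1_c(\Omega)$. By \eqref{green}, the functions $\tau\mapsto\iint\Theta[F_k(\tau)]\xi$ are uniformly Lipschitz on $[0,1]$, up to an error that tends to zero uniformly. They converge in $L^1(0,1)$ to the constant $\iint\Theta[\M]\xi$, and therefore they converge uniformly.

In particular $\Theta[F_k(0)]\rightharpoonup\Theta[\M]$ for every $\Theta\in C_c^1(\R\times\R^3)$. Applying this also to $\Theta^2$ gives strong convergence in $L^2$. Take $\Theta=\chi_K(p)\zeta(v)$ and use \eqref{trunc} and \eqref{bounds}. We conclude that
\[
F^{\eps_k}(t)=F_k(0)\to\M\quad\text{in }L^1(\Omega\times\R^3).
\]
By \eqref{rho}, the compactness of $W^{2,5/3}\subset W^{1,1}$ and (F5), $\phi^{\eps_k}(t)\to\Phi[\rho(t),\beta]$ in $W^{1,1}$. By the $H^1$ bound, the convergence holds in $W^{1,r}$ for $r<2$, and weakly in $H^1$.

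In case (I), lower semicontinuity of the energy and of the entropy gives \eqref{adm}. So $(\beta,u)\in\A(t)$ in both cases. The subsequence $\eps_k$ in Step 1 was arbitrary, and \eqref{rel} follows.

The inequalities \eqref{adm} confine $\beta$ to a compact subset of $(0,\infty)$ that does not depend on $t$, because $h\ge-\log|\Omega|$. By Lemma \ref{PB}(2), there is a constant $C_*$ such that $N[\rho(t),\beta]\le C_*$ for all $(\beta,u)\in\A(t)$. Hence $(n^\eps-C_*)_+\to0$ in $L^1((0,T)\times\Omega)$, and the weak limit satisfies $n\le C_*$. It follows that
\begin{equation}\label{reg}
\nabla\phi\in L^\infty(0,T;W^{1,5/3}(\Omega)).
\end{equation}
Lemma \ref{kato} now gives $\|f(t)\|_{L^2}=\|f_0\|_{L^2}\ge\|f^\eps(t)\|_{L^2}$. So $f^\eps(t)\to f(t)$ strongly in $L^2$, and in $L^1$ by the energy bound. This proves \eqref{c1} and Theorem \ref{T2}(1).

In case (T), $\A(t)$ is a single point, so $F^\eps(t)$ and $\phi^\eps(t)$ converge for a.e.\ $t$. Dominated convergence gives \eqref{c2} and \eqref{c3}. In particular $\phi=\Phi[\rho,1]$, and by Step 1 the function $f$ is a weak solution of \eqref{ion}. This proves Theorem \ref{T1}, apart from its last sentence.

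\medskip
\textit{Step 6. Determination of the temperature and uniqueness of the limit.}

Let $(\bar f,\bar\beta)$ be a regular solution on $[0,T]$, and in case (I) assume \eqref{prep}. Write $\bar\rho=\int\bar f\,dv$, $\bar\phi=\Phi[\bar\rho,\bar\beta]$, $\bar n=N[\bar\rho,\bar\beta]$ and
\[
\delta(t)=\|f(t)-\bar f(t)\|_{L^1(\Omega\times\R^3)}.
\]
We claim that
\begin{equation}\label{key}
|\beta-\bar\beta(t)|\le C\delta(t)\qquad\text{for all }(\beta,u)\in\A(t),\ t\in[0,T].
\end{equation}
This is trivial in case (T), so we assume (I).

We first check that the regular solution conserves the electron entropy. The operator $-\Delta+\bar\beta\bar n$ with Neumann condition is invertible from $H^2$ to $L^2$. By the implicit function theorem, $\log\bar n\in C^1([0,T];H^2)$. The Vlasov and Poisson equations give
\[
\frac d{dt}\frac12\iint|v|^2\bar f=-\int_\Omega\bar\phi\,\partial_t\bar\rho,\qquad
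\frac d{dt}W[\bar\rho,\bar\beta]=\int_\Omega\bar\phi\,(\partial_t\bar\rho-\partial_t\bar n).
\]
Since $\log\bar n-\bar\beta\bar\phi$ does not depend on $x$ and $\int\partial_t\bar n=0$,
\[
0=\frac d{dt}\mathsf E(\bar f,\bar\beta,0)=-\frac{3\bar\beta'}{2\bar\beta^2}-\int_\Omega\bar\phi\,\partial_t\bar n=-\frac1{\bar\beta}\frac d{dt}\mathsf H(\bar\rho,\bar\beta).
\]
Thus, by \eqref{adm} and \eqref{prep}, every $(\beta,u)\in\A(t)$ satisfies
\[
\mathsf E(f(t),\beta,u)\le\mathsf E(\bar f(t),\bar\beta(t),0),\qquad \mathsf H(\rho(t),\beta)\le\mathsf H(\bar\rho(t),\bar\beta(t)).
\]
If $\bar f$ is supported in $\{|v|\le R_0\}$, then $\iint|v|^2f\ge\iint|v|^2\bar f-R_0^2\delta$. By Lemma \ref{PB}(2), replacing $\rho$ by $\bar\rho$ changes $W$ and $h$ by at most $C\delta$. Therefore
\begin{align}
\frac3{2\beta}+\frac{|u|^2}2+W[\bar\rho,\beta]&\le\frac3{2\bar\beta}+W[\bar\rho,\bar\beta]+C\delta,\label{e}\\
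\frac32\log\beta+h[\bar\rho,\beta]&\le\frac32\log\bar\beta+h[\bar\rho,\bar\beta]+C\delta.\label{h}
\end{align}
We now use Lemma \ref{PB}(3). If $\beta\le\bar\beta$, then \eqref{e} gives $1/\beta-1/\bar\beta\le C\delta$. If $\beta\ge\bar\beta$, then \eqref{h} gives $\log(\beta/\bar\beta)\le C\delta$. Since $\beta$ and $\bar\beta$ stay in a compact subset of $(0,\infty)$, the claim \eqref{key} follows.

By \eqref{rel}, \eqref{contr} and \eqref{key}, we have $\limsup\|n^\eps(t)-\bar n(t)\|_{L^1}\le C\delta(t)$ for a.e.\ $t$. These norms are bounded by $2$. Weak lower semicontinuity, Fatou's lemma and (F5) then yield
\begin{equation}\label{field}
\int_0^t\|\nabla\phi-\nabla\bar\phi\|_{L^1}ds\le C\int_0^t\big(\|\rho-\bar\rho\|_{L^1}+\|n-\bar n\|_{L^1}\big)ds\le C\int_0^t\delta(s)\,ds.
\end{equation}

We finish with the $L^1$ weak--strong argument for Vlasov equations (compare \cite{LS}). The difference $g=f-\bar f$ has zero initial datum and is a weak solution, with specular reflection, of
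\[
\partial_tg+v\cdot\nabla_xg-\nabla\phi\cdot\nabla_vg=(\nabla\phi-\nabla\bar\phi)\cdot\nabla_v\bar f .
\]
The function $\int|\nabla_v\bar f|\,dv$ is bounded. By \eqref{reg}, Lemma \ref{kato} and \eqref{field},
\[
\delta(t)\le C\int_0^t\delta(s)\,ds .
\]
Gronwall's lemma gives $f=\bar f$ on $[0,T]$.

By \eqref{key} and \eqref{e}, the set $\A(t)$ now contains no point other than $(\bar\beta(t),0)$. As in Step 5, \eqref{c2} and \eqref{c3} follow with $\beta=\bar\beta(t)$. The limit does not depend on the subsequence, so the whole family converges. This completes the proofs of Theorems \ref{T1} and \ref{T2}. \qed

\begin{thebibliography}{99}
\small
\bibitem{BGNS} C. Bardos, F. Golse, T. T. Nguyen and R. Sentis, The Maxwell--Boltzmann approximation for ion kinetic modeling, Phys. D 376--377 (2018), 94--107.
\bibitem{B91} F. Bouchut, Global weak solution of the Vlasov--Poisson system for small electrons mass, Comm. Partial Differential Equations 16 (1991), 1337--1365.
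\bibitem{BD} F. Bouchut and L. Desvillettes, A proof of the smoothing properties of the positive part of Boltzmann's kernel, Rev. Mat. Iberoamericana 14 (1998), 47--61.
\bibitem{BS} H. Brezis and W. A. Strauss, Semi-linear second-order elliptic equations in $L^1$, J. Math. Soc. Japan 25 (1973), 565--590.
\bibitem{DG} J.-S. Darroz\`es and J.-P. Guiraud, G\'en\'eralisation formelle du th\'eor\`eme H en pr\'esence de parois, C. R. Acad. Sci. Paris A 262 (1966), 1368--1371.
\bibitem{D} L. Desvillettes, Convergence to equilibrium in large time for Boltzmann and B.G.K. equations, Arch. Rational Mech. Anal. 110 (1990), 73--91.
\bibitem{DD} L. Desvillettes and J. Dolbeault, On long time asymptotics of the Vlasov--Poisson--Boltzmann equation, Comm. Partial Differential Equations 16 (1991), 451--489.
\bibitem{DL} R. J. DiPerna and P.-L. Lions, On the Cauchy problem for Boltzmann equations: global existence and weak stability, Ann. of Math. 130 (1989), 321--366.
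\bibitem{DLM} R. J. DiPerna, P.-L. Lions and Y. Meyer, $L^p$ regularity of velocity averages, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 8 (1991), 271--287.
\bibitem{EM} N. El Ghani and N. Masmoudi, Diffusion limit of the Vlasov--Poisson--Fokker--Planck system, Commun. Math. Sci. 8 (2010), 463--479.
\bibitem{FG} P. Flynn and Y. Guo, The massless electron limit of the Vlasov--Poisson--Landau system, Comm. Math. Phys. 405 (2024).
\bibitem{G} F. Golse, The Boltzmann equation and its hydrodynamic limits, in Handbook of Differential Equations: Evolutionary Equations, Vol. II, Elsevier, 2005, 159--301.
\bibitem{GGPS} E. Grenier, Y. Guo, B. Pausader and M. Suzuki, Derivation of the ion equation, Quart. Appl. Math. 78 (2020), 305--332.
\bibitem{GPI} M. Griffin-Pickering and M. Iacobelli, Global well-posedness for the Vlasov--Poisson system with massless electrons in the 3-dimensional torus, Comm. Partial Differential Equations 46 (2021), 1892--1939.
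\bibitem{H} M. Herda, On massless electron limit for a multispecies kinetic system with external magnetic field, J. Differential Equations 260 (2016), 7861--7891.
\bibitem{HR} M. Herda and L. M. Rodrigues, Large-time behavior of solutions to Vlasov--Poisson--Fokker--Planck equations: from evanescent collisions to diffusive limit, J. Stat. Phys. 170 (2018), 895--931.
\bibitem{LS} L. Lafleche and C. Saffirio, Strong semiclassical limits from Hartree and Hartree--Fock to Vlasov--Poisson equations, Anal. PDE 16 (2023), 891--926.
\bibitem{L} P.-L. Lions, Compactness in Boltzmann's equation via Fourier integral operators and applications I, II, III, J. Math. Kyoto Univ. 34 (1994), 391--427, 429--461, 539--584.
\bibitem{MT} N. Masmoudi and M. L. Tayeb, Diffusion limit of a semiconductor Boltzmann--Poisson system, SIAM J. Math. Anal. 38 (2007), 1788--1807.
\bibitem{Mi00a} S. Mischler, On the trace problem for solutions of the Vlasov equation, Comm. Partial Differential Equations 25 (2000), 1415--1443.
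\bibitem{Mi00} S. Mischler, On the initial boundary value problem for the Vlasov--Poisson--Boltzmann system, Comm. Math. Phys. 210 (2000), 447--466.
\bibitem{Mi10} S. Mischler, Kinetic equations with Maxwell boundary conditions, Ann. Sci. \'Ec. Norm. Sup\'er. 43 (2010), 719--760.
\bibitem{PS} B. Perthame and P. E. Souganidis, A limiting case for velocity averaging, Ann. Sci. \'Ec. Norm. Sup\'er. 31 (1998), 591--598.
\bibitem{WLL} H. Wu, T.-C. Lin and C. Liu, Diffusion limit of kinetic equations for multiple species charged particles, Arch. Ration. Mech. Anal. 215 (2015), 419--441; arXiv:1306.3053.
\end{thebibliography}

\end{document}
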